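\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[Singularity for the Boussinesq equations with supercritical viscosity]
{Finite-time singularity for the Boussinesq equations with slightly supercritical viscosity on the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
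We study the unforced two-dimensional Boussinesq equations on the half-plane, with a stress-free boundary, no thermal diffusion, and viscosity $\Lambda/m(\Lambda)$, where $\Lambda=(-\Delta)^{1/2}$ and $m$ grows slowly. In the whole plane, Hmidi, Keraani and Rousset proved global regularity for the critical viscosity $\Lambda$.

We prove that a fluid at rest with smooth, compactly supported temperature can develop a singularity in finite time under the Osgood-type condition
\[
 \int^\infty\Big(\int^r m(s)^2\,\frac{\mathrm ds}{s}\Big)^{-1/2}\frac{\mathrm dr}{r}<\infty .
\]
This covers the viscosities $\Lambda^\gamma$ for all $\gamma<1$ close to $1$, and $\Lambda/\log^\beta(e+\Lambda)$ for all $\beta>\frac12$. For the viscosity $\Lambda$, all solutions in the same class are global. Hence the critical exponent $\gamma=1$ is sharp on the half-plane. The proof adapts the barrier method for generalized SQG patches, in the form given to it by Miao, Tan, Xue and Xue.
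\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We consider the Boussinesq equations without thermal diffusion on $\RR^2_+\triangleq\RR\times(0,\infty)$,
\begin{equation}\label{eq:B}
\begin{aligned}
 \partial_tu+u\cdot\nabla u+\nabla p+\cL u&=\theta e_2,\qquad \dv u=0,\\
 \partial_t\theta+u\cdot\nabla\theta&=0,\\
 (u,\theta)|_{t=0}&=(u_0,\theta_0),
\end{aligned}
\end{equation}
with the stress-free boundary condition $u_2=\partial_2u_1=0$ on $\partial\RR^2_+$. Here $u$ is the velocity, $p$ is the pressure and $\theta$ is the temperature. The viscosity is $\cL=\ell(\Lambda)$, where $\Lambda^2$ is the Stokes operator with this boundary condition.

Throughout, we extend $u_1,p$ evenly and $u_2,\theta$ oddly in $x_2$. Then \eqref{eq:B} holds on $\RR^2$, and $\cL$ is the Fourier multiplier with symbol $\ell(|\xi|)$. The temperature need not vanish on the boundary, so its extension may jump there. We make the following hypothesis, in which $\eps\in(0,\frac1{20}]$ is a small absolute constant fixed in Section~\ref{sec:sing}.
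\begin{itemize}
\item[$(\mathbf H)$] The function $\ell\ge0$ is continuous on $[0,\infty)$. There is $r_0\ge1$ such that $\ell(r)=r/m(r)$ for $r\ge r_0$, where $m$ is smooth, positive and non-decreasing, and
\[
 \big|\big(r\tfrac{\mathrm d}{\mathrm dr}\big)^n\log m(r)\big|\le\eps,\qquad r\ge r_0,\quad 1\le n\le20 .
\]
\end{itemize}
The main examples are the following.
\begin{itemize}
\item $m\equiv1$, which gives the critical viscosity $\cL=\Lambda$.
\item $m(r)=r^{1-\gamma}$ with $1-\eps\le\gamma<1$, which gives the supercritical viscosity $\cL=\Lambda^\gamma$.
\item $m(r)=\log^\beta(e+r)$ with $\beta>0$, which gives a logarithmically supercritical viscosity.
\end{itemize}

\subsection{Global regularity versus finite-time singularity}
In the whole plane, global regularity for $\cL=-\Delta$ was proved by Chae \cite{Chae} and by Hou and Li \cite{HL}. Hmidi, Keraani and Rousset \cite{HKR} reached $\cL=\Lambda$. Jiu, Miao, Wu and Zhang \cite{JMWZ} treated a range of cases in which the orders of the viscosity and of the thermal diffusion add up to $1$.

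The exponent $1$ is critical for a simple reason. Balancing viscosity and buoyancy gives $\curl u\approx\cL^{-1}\partial_1\theta$, and the strongest a priori information on $\theta$ is that it is bounded. For $\cL=\Lambda$ this makes $u$ log-Lipschitz, while for $\cL=\Lambda^\gamma$ with $\gamma<1$ it only makes $u$ H\"older continuous. It has remained an open problem whether this threshold belongs to the equation, that is, whether singularities can form as soon as $\gamma<1$.

Much is known about singularities when $\cL=0$. Elgindi and Jeong \cite{EJ} constructed them in a sector. Chen and Hou did so in the presence of a boundary, first for H\"older data \cite{CH1} and then for smooth data with computer assistance \cite{CH2}. Alp\"oge and Buckmaster \cite{AB} obtained blow-up with smooth forcing. For $\cL=-\Delta$, Kiselev, Park and Yao \cite{KPY} proved infinite-time growth of derivatives of $\theta$. We are not aware of any singularity result for \eqref{eq:B} with a viscosity of order close to $1$.

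\subsection{Fronts on a rigid boundary}
For active scalars, a boundary is known to turn a slight loss of the log-Lipschitz bound into a singularity. Kiselev and \v Sver\'ak \cite{KS} observed that near a hyperbolic point on the boundary, the strain accumulated from all larger scales dominates the rest of the velocity gradient. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} combined this with a moving barrier and proved blow-up for modified SQG patches; see also \cite{GP,Z}.

The work closest to ours is that of Miao, Tan, Xue and Xue \cite{MTXX}. They consider patches transported by $u=\nabla^\perp(-\Delta)^{-1}m(\Lambda)\theta$. They show that the kernel is comparable to $m(1/|x|)$ times the Euler kernel near the origin, and they move the barrier by an ODE whose speed is dictated by the accumulated strain. The barrier collapses in finite time if $\int^\infty\frac{\mathrm dr}{r(\log r)m(r)}<\infty$. We take this strategy from their paper.

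In all these works the strain comes from a scalar that is odd in $x_1$ and nearly constant in a quadrant. That source is not available for \eqref{eq:B}. Only $\partial_1\theta$ produces vorticity, and a straight vertical front produces no accumulated strain. We use a single front instead, and show that it creates the required strain by tilting.

\subsection{Main results}
Let $\mathbf X$ be the space of divergence-free fields in $H^1(\RR^2)\cap C^{5/4}(\RR^2)$ with the parities above, where $C^{5/4}=C^{1,1/4}$. For $u_0\in\mathbf X$ and compactly supported Lipschitz $\theta_0$ on $\overline{\RR^2_+}$, there is a unique regular solution on a maximal interval $[0,T^*)$; see Proposition~\ref{prop:lwp}. We call $\theta_0\in C_c^\infty(\overline{\RR^2_+})$ a \emph{front of width $d$} if $0\le\theta_0\le1$, $\operatorname{supp}\theta_0\subset[-3,3]\times[0,3]$, and
\[
 \theta_0=0\ \text{ on }[-2,-d]\times[0,2],\qquad \theta_0=1\ \text{ on }[d,2]\times[0,2].
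\]

\begin{theorem}\label{thm:blow}
There is an absolute constant $\eps>0$ with the following property. Assume $(\mathbf H)$ and the Osgood-type condition
\begin{equation}\label{eq:Osg}
 \int_{2r_0}^\infty\Big(\int_{r_0}^r m(s)^2\,\frac{\mathrm ds}{s}\Big)^{-1/2}\frac{\mathrm dr}{r}<\infty .
\end{equation}
Let $u_0\in\mathbf X$, for instance $u_0=0$, and let $T>0$. If $d>0$ is small enough and $\theta_0$ is any front of width $d$, then the solution of \eqref{eq:B} has $T^*\le T$. Moreover,
\[
 \sup_{t<T^*}\|u(t)\|_{C^{3/4}}<\infty,\qquad \sup_{t<T^*}\|\partial_1\theta(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

The theorem of \cite{HKR} does not apply to a temperature whose extension is discontinuous. We therefore check that its conclusion holds in our class.

\begin{theorem}\label{thm:glob}
Let $\cL=\Lambda$. Then $T^*=\infty$ for every $u_0\in\mathbf X$ and every compactly supported Lipschitz $\theta_0$ on $\overline{\RR^2_+}$.
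\end{theorem}

\begin{remark}[Criticality of the viscosity $\Lambda$]
Condition \eqref{eq:Osg} holds for every positive power $m(r)=r^{1-\gamma}$. For $m(r)=\log^\beta(e+r)$ it holds exactly when $\beta>\frac12$. We obtain the following picture.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ll}
\hline
$\cL=\Lambda$ & Global regularity\\
$\cL=\Lambda/\log^\beta(e+\Lambda)$, \ $\beta>\frac12$ & Finite-time blow-up\\
$\cL=\Lambda^\gamma$, \ $1-\eps\le\gamma<1$ & Finite-time blow-up\\ \hline
\end{tabular}
\end{center}
\end{remark}

\begin{remark}
We do not treat $\gamma<1-\eps$ or $0<\beta\le\frac12$, and we do not claim that \eqref{eq:Osg} is necessary. The boundary is essential to the proof. In the whole plane, global well-posedness with logarithmically supercritical viscosity is stated in \cite{KRTW} for a Besov class of continuous temperatures. The odd extension of a front is outside that class.
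\end{remark}

\subsection{Organization of the paper}
Following \cite{HKR}, we write $u=\cB\theta+v$, where $\cB\theta$ is the velocity given by the balance of viscosity and buoyancy. In Section~\ref{sec:kernel} we find the kernel of $\cB$ and compute the velocity of a vertical front. In Section~\ref{sec:local} we set up the local theory and show that, for a short time, $v$ is regular uniformly in the width of the front.

Section~\ref{sec:sing} contains the proof of Theorem~\ref{thm:blow}. A vertical front moves fastest on the boundary, so it tilts. The tilted part above height $h$ exerts a hyperbolic strain $S(h,t)$ on everything below, which opposes the tilt and compresses the front. The main new step is that this competition closes into a Riccati equation,
\[
 \partial_tS\approx \pi^{-2}b(h)^2-S^2,\qquad b(h)^2\approx\int^{1/h}m(s)^2\,\frac{\mathrm ds}s .
\]
Thus $S$ becomes comparable to $b$, which is much larger than the local velocity gradients of size $m(1/h)$ that deform the barrier. We can then confine the front by a barrier whose base shrinks according to $Z'=-cZb(Z)$. By \eqref{eq:Osg}, $Z$ vanishes in finite time. Local existence and Theorem~\ref{thm:glob} are proved in Appendix~\ref{app}.

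The letter $C$ and the symbol $O(\cdot)$ involve absolute constants only, independent of $\eps$. The letter $K$ denotes constants that may depend on $\cL$, and on further quantities when indicated.

\section{The kernel function for the buoyancy-driven velocity}\label{sec:kernel}
Let $\varphi$ be smooth, radial and supported in $\{\frac12\le|\xi|\le2\}$, with $\sum_{j\in\mathbb Z}\varphi(2^{-j}\xi)=1$ for $\xi\neq0$. Put $\Delta_j=\varphi(2^{-j}D)$, and fix an integer $j_0$ with $2^{j_0-1}\ge r_0$. Let $\PP$ be the Leray projection and $\nabla^\perp=(-\partial_2,\partial_1)$. Since $\PP(\theta e_2)=\nabla^\perp\Delta^{-1}\partial_1\theta$, we have
\begin{equation}\label{eq:defB}
 \cB\theta\triangleq\sum_{j\ge j_0}\cL^{-1}\Delta_j\PP(\theta e_2)=\nabla^\perp\partial_1N*\theta,\qquad N\triangleq\sum_{j\ge j_0}N_j,
\end{equation}
where $\widehat{N_j}(\xi)=-\varphi(2^{-j}\xi)\,m(|\xi|)\,|\xi|^{-3}$. Write $\mu(h)\triangleq m(1/h)$. By $(\mathbf H)$,
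\begin{equation}\label{eq:mu}
 \mu(h')\le\mu(h)\le(h'/h)^\eps\mu(h'),\qquad 0<h\le h'\le1/r_0 .
\end{equation}

\begin{lemma}\label{lem:N}
Assume $(\mathbf H)$. The function $N$ is radial and continuous, $N\in W^{2,1}(\RR^2)$, and $\nabla^nN$ is integrable outside every neighborhood of $0$ for $n\le4$. There is $h_0\in(0,\frac1{4r_0}]$ such that
\begin{equation}\label{eq:N}
 \Big|\nabla^nN(x)-\frac{\mu(|x|)}{2\pi}\nabla^n|x|\Big|\le C\eps\,\mu(|x|)\,|x|^{1-n},\qquad 0<|x|\le h_0,\quad 1\le n\le4 .
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives $|\nabla^nN_j(x)|\le Cm(2^j)2^{j(n-1)}(1+2^j|x|)^{-10}$ for $0\le n\le 4$. Since $m(2^j)\le K2^{\eps j}$, the first assertions follow.

For $j\in\mathbb Z$, let $N_j^0$ be defined as $N_j$ with $m\equiv1$. The Fourier transform of $|x|$ is $-2\pi|\xi|^{-3}$ away from the origin, so $\sum_{j\in\mathbb Z}\nabla^nN_j^0=\frac1{2\pi}\nabla^n|x|$ for $n\ge1$ and $x\ne0$. Fix $x$ and put $\lambda=2^j|x|$. Then
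\[
 |\nabla^nN_j^0(x)|\le C|x|^{1-n}\min\{\lambda,\lambda^{-2}\},\qquad 1\le n\le 4,
\]
where for $n=1$ we use $\nabla N^0_j(0)=0$. For $j\ge j_0$, the function $m(|\xi|)/\mu(|x|)-1$ and its derivatives in the variable $2^{-j}\xi$ up to order $20$ are $O(\eps(\lambda+\lambda^{-1})^{1/4})$ on the support of $\varphi(2^{-j}\cdot)$. Hence
\[
 |\nabla^nN_j(x)-\mu(|x|)\nabla^nN_j^0(x)|\le C\eps\mu(|x|)|x|^{1-n}(\lambda+\lambda^{-1})^{1/4}\min\{\lambda,\lambda^{-2}\}.
\]
This is summable over $j\ge j_0$. The remaining terms $\mu(|x|)\nabla^nN_j^0$, $j<j_0$, add up to $O(\mu(|x|)|x|^{1-n}2^{j_0}|x|)$. It suffices to take $h_0\le\eps2^{-j_0}$.
\end{proof}

\begin{lemma}\label{lem:vert}
Let $\theta_*(y)\triangleq\mathbf 1_{\{y_1>0\}}\sgn y_2$. For $y_2\ge0$ and $0<|y|\le h_0$,
\[
 (\cB\theta_*)_1(y)-(\cB\theta_*)_1(0)=-\frac{1+O(\eps)}{\pi}\,|y|\,\mu(|y|),\qquad |(\cB\theta_*)_2(y)|\le C|y|\,\mu(|y|).
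\]
\end{lemma}

\begin{proof}
We have $\partial_1\theta_*=\delta_0(y_1)\sgn y_2$, and $N$ is even in $y_2$. Therefore $\partial_1N*\theta_*=2\int_0^{y_2}N(y_1,s)\dd s$, and
\[
 \cB\theta_*(y)=\Big(-2N(y),\ 2\int_0^{y_2}\partial_1N(y_1,s)\dd s\Big).
\]
Now use \eqref{eq:N} with $n=1$, together with $\int_0^h\mu(s)\dd s=(1+O(\eps))h\mu(h)$, which follows from \eqref{eq:mu}.
\end{proof}

\section{Local regularity for the Boussinesq equations}\label{sec:local}
We assume $(\mathbf H)$ in this section. Norms refer to the extensions to $\RR^2$, except that $\|\nabla\theta\|_{L^\infty}$ is taken on $\RR^2_+$. Note that $\partial_1\theta$ is bounded on $\RR^2$ if $\theta$ is Lipschitz on $\RR^2_+$.

\subsection{Regular solutions}
\begin{definition}
Let $u_0\in\mathbf X$, and let $\theta_0$ be Lipschitz and compactly supported on $\overline{\RR^2_+}$. A regular solution on $[0,T)$ is a distributional solution of \eqref{eq:B} such that $u\in C([0,T);L^2)\cap L^\infty_{\rm loc}([0,T);\mathbf X)$ and $\theta$ is transported by the flow of $u$.
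\end{definition}

The flow preserves $\overline{\RR^2_+}$ and its boundary. All $L^q$ norms of $\theta$ are conserved, and
\begin{equation}\label{eq:basic}
 \|u(t)\|_{L^2}\le\|u_0\|_{L^2}+t\|\theta_0\|_{L^2},\qquad
 \|\nabla\theta(t)\|_{L^\infty}\le\|\nabla\theta_0\|_{L^\infty}e^{\int_0^t\|\nabla u\|_{L^\infty}} .
\end{equation}

\begin{proposition}\label{prop:lwp}
For such data there is a unique regular solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|u(t)\|_{C^{3/4}}+\|\partial_1\theta(t)\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{proposition}

The proof is given in Appendix~\ref{app}. It does not enter the estimates below.

\subsection{Estimates along trajectories}
Let $v\triangleq u-\cB\theta$ and $v_0\triangleq u_0-\cB\theta_0$. Write $\ell_j=\ell(2^j)$, $E_j(t)=e^{-t\ell_j/8}$, and let $[\,\cdot\,]_\sigma$ be the H\"older seminorm of order $\sigma$. We remove the drift by passing to a moving frame, a device used for drift-diffusion equations in \cite{CV,Si}.

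\begin{lemma}\label{lem:duh}
For a regular solution, $j>j_0$ and $\sigma,\sigma'\in(0,1)$,
\begin{align}
 \|\Delta_ju(t)\|_{L^\infty}&\le KE_j(t)\|\Delta_ju_0\|_{L^\infty}
 +K\int_0^tE_j(t-s)\big(f_j+2^{j(1-\sigma-\sigma')}[u]_\sigma[u]_{\sigma'}\big)\dd s,\label{eq:duhu}\\
 \|\Delta_jv(t)\|_{L^\infty}&\le KE_j(t)\|\Delta_jv_0\|_{L^\infty}
 +K\int_0^tE_j(t-s)\big(2^{j(1-2\sigma)}[u]_\sigma^2+2^{j(1-\sigma)}\ell_j^{-1}[u]_\sigma\|\theta\|_{L^\infty}\big)\dd s,\label{eq:duhv}
\end{align}
where $f_j=\min\{\|\theta\|_{L^\infty},2^{-j}\|\partial_1\theta\|_{L^\infty}\}$.
\end{lemma}

\begin{proof}
Fix $(x,t)$, and let $X(s)$ be the trajectory with $X(t)=x$. For a function $g$, put $g^\sharp(y,s)=g(X(s)+y,s)$. Let $W(y,s)=u^\sharp(y,s)-u^\sharp(0,s)$. Then $\partial_s\theta^\sharp=-\dv(W\theta^\sharp)$, and
\begin{align*}
 (\partial_s+\cL)\Delta_ju^\sharp&=\Delta_j\PP(\theta^\sharp e_2)-\Delta_j\PP\dv(W\otimes W),\\
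 (\partial_s+\cL)\Delta_jv^\sharp&=\cL^{-1}\Delta_j\PP\big(e_2\dv(W\theta^\sharp)\big)-\Delta_j\PP\dv(W\otimes W).
\end{align*}
By $(\mathbf H)$, the kernels of $e^{-\tau\cL}\Delta_j\PP\dv$ and $\ell_j\cL^{-1}e^{-\tau\cL}\Delta_j\PP\dv$ are bounded by $K2^{3j}E_j(\tau)(1+2^j|y|)^{-10}$. Evaluate Duhamel's formula at $y=0$ and use $|W(y)|\le[u]_\sigma|y|^\sigma$, and likewise with $\sigma'$. The buoyancy term is estimated either directly or through $\PP(\theta e_2)=\nabla^\perp\Delta^{-1}\partial_1\theta$.
\end{proof}

Since $\ell_j\ge K^{-1}2^{7j/8}$, we have $\int_0^tE_j\le K\min\{t,2^{-7j/8}\}\le Kt^{1/7}2^{-3j/4}$. Take $\sigma=\sigma'=\frac34$, and bound the frequencies $j\le j_0$ by $\|u\|_{L^2}$ and $\|\theta\|_{L^\infty}$. With $M_t\triangleq\sup_{s\le t}\|u(s)\|_{C^{3/4}}$ we get
\begin{align}
 \|u(t)\|_{C^{3/4}}&\le K\big(\|u_0\|_{C^{3/4}}+\|u(t)\|_{L^2}\big)+Kt^{1/7}\big(\|\theta_0\|_{L^\infty}+M_t^2\big),\label{eq:u34}\\
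 \|u(t)\|_{C^{5/4}}&\le K\big(\|u_0\|_{C^{5/4}}+\|u(t)\|_{L^2}\big)+Kt^{1/7}\big(\sup_{s\le t}\|\partial_1\theta(s)\|_{L^\infty}+M_t^2\big),\label{eq:u54}\\
 \|v(t)\|_{C^{5/4}}&\le K\Big(\sup_{j>j_0}2^{5j/4}E_j(t)\|\Delta_jv_0\|_{L^\infty}+\|u(t)\|_{L^2}+\|\theta_0\|_{L^\infty}\Big)
 +Kt^{1/7}\big(\|\theta_0\|_{L^\infty}^2+M_t^2\big).\label{eq:v54}
\end{align}

\subsection{Control of inertia}
The next bounds involve no derivative of the temperature.

\begin{proposition}\label{prop:inertia}
There are $T_0\in(0,1]$, $M$ and $K$, depending only on $\cL$ and on upper bounds for $\|u_0\|_{\mathbf X}$ and $\|\theta_0\|_{L^2\cap L^\infty}$, such that
\[
 \|u(t)\|_{C^{3/4}}\le M,\qquad \|v(t)\|_{C^{5/4}}\le Kt^{-1/2},\qquad 0<t<\min\{T_0,T^*\}.
\]
\end{proposition}

\begin{proof}
By interpolation, $M_t$ is continuous. The first bound therefore follows from \eqref{eq:basic}, \eqref{eq:u34} and a continuity argument. Next, $\|\Delta_jv_0\|_{L^\infty}\le K(2^{-5j/4}+\ell_j^{-1})$, and
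\[
 2^{5j/4}\ell_j^{-1}E_j(t)\le K\ell_j^{3/7}e^{-t\ell_j/8}\le Kt^{-3/7}.
\]
The second bound now follows from \eqref{eq:v54}.
\end{proof}

\section{Finite-time singularity for the Boussinesq equations}\label{sec:sing}
In this section we prove Theorem~\ref{thm:blow}. Put $A\triangleq10^4$ and $\delta\triangleq\eps^{1/4}$. Each smallness requirement on $\eps$ below involves only absolute constants.

The constants $K$ may now depend on $\cL$ and $u_0$, but not on $d$, $\theta_0$ or $t$. We write $\nu$ for a function of the form $Kt^{-1/2}$, where $K$ may increase from line to line.

\subsection{Set-up and mechanism for finite-time singularity}
For $0<h\le h_0$, define
\[
 b(h)\triangleq\Big(\frac{\mu(h_0)^2}{\eps}+\int_h^{h_0}\mu(s)^2\,\frac{\mathrm ds}s\Big)^{1/2},\qquad
 w(h)\triangleq\frac{Ah\mu(h)}{b(h)},\qquad k(h)\triangleq\frac{\mu(h)}{\pi h^2}.
\]
Here $b$ is the expected strain, $w$ is the half-width of the barrier, and $k$ is the strain kernel on the vertical axis. Since $-\eps\le h\mu'/\mu\le0$, we have $\mu(h)^2\le\mu(h_0)^2+2\eps\int_h^{h_0}\mu^2\,\mathrm ds/s\le2\eps b(h)^2$. Also $hb'/b=-\mu^2/(2b^2)$. Consequently
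\begin{equation}\label{eq:bw}
 \mu\le C\delta^2b,\qquad w(h)\le C\delta^2h,\qquad -\eps\le\frac{hb'}b\le0,\qquad\Big|\frac{hw'}w-1\Big|\le\eps .
\end{equation}
In particular $w$ and $hb$ are increasing, and each of $\mu,b,w$ takes comparable values at comparable points. Further, $wk=-\frac{2A}\pi b'$ and $b^2\le\mu^2(\eps^{-1}+\log(h_0/h))$, so
\begin{equation}\label{eq:wk}
 \int_h^{h_0}w(s)k(s)\dd s\le Cb(h),\qquad h^{5/4}\le Kw(h).
\end{equation}

Define $Z_0$ by $w(Z_0)=4d$, and let
\begin{equation}\label{eq:Z}
 Z'(t)=-A^{-1}Z(t)\,b(Z(t)),\qquad Z(0)=Z_0 .
\end{equation}
By \eqref{eq:Osg}, $Z$ vanishes at the finite time
\[
 T_d\triangleq A\int_0^{Z_0}\frac{\mathrm dh}{h\,b(h)},
\]
and $Z_0,T_d\to0$ as $d\to0$. Because $hb$ is increasing,
\begin{equation}\label{eq:Zdot}
 |Z'(t)|\le A^{-1}h\,b(h)\qquad\text{for }Z(t)\le h\le h_0 .
\end{equation}

Let $h_1\triangleq h_0/16$, and let $T_0,M$ be as in Proposition~\ref{prop:inertia}. They can be chosen the same for all fronts. We take $d$ so small that
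\begin{equation}\label{eq:small}
 Z_0\le\frac{h_1}2,\qquad T_d\le\min\{T,T_0\},\qquad d+2MT_d\le\frac12w\Big(\frac{h_1}4\Big)\le\frac{h_1}4,\qquad \int_0^{T_d}\nu\dd t\le\frac1{100},
\end{equation}
the last condition for each of the finitely many functions $\nu$ that occur. It implies $t\nu(t)\le1$ for $t\le T_d$. From now on $t<\min\{T^*,T_d\}$.

Let $(q(t),0)$ be the trajectory starting at the origin. We work in the coordinates $y=x-(q(t),0)$. In them $\theta$ is transported by
\[
 U(y,t)\triangleq u\big((q(t),0)+y,t\big)-u\big((q(t),0),t\big),\qquad |U|\le2M .
\]
Let $\Gamma_t$ be the image of the initial transition layer $\Gamma_0=[-d,d]\times[0,2]$ under the flow of $U$. Our aim is to propagate the barrier condition
\begin{equation}\label{eq:boot}
 |y_1|\le w(y_2+Z(t))\qquad\text{for all }y\in\Gamma_t\text{ with }y_2\le h_0/2 .
\end{equation}
Put
\[
 Q\triangleq[-1,1]\times[0,h_0/2],\qquad \mathbb K(t)\triangleq\{y\in Q:|y_1|\le w(y_2+Z(t))\},\qquad\widetilde\theta\triangleq\theta-\theta_* .
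\]

If \eqref{eq:boot} holds, then $\widetilde\theta=0$ in $Q\setminus\mathbb K(t)$ for $y_2>0$. Indeed, by \eqref{eq:small} each of the two components of $Q\setminus\mathbb K(t)$ is the image of a connected subset of $([-2,2]\times[0,2])\setminus\Gamma_0$. This subset contains the preimage of $(1,0)$ or of $(-1,0)$, which decides the side of $\Gamma_0$ on which it lies. We shall use nothing about $\theta$ inside $\mathbb K(t)$ except $|\widetilde\theta|\le1$.

Finally, define the displacement of the front at height $s$, and the strain it generates below height $h$, by
\[
 a(s,t)\triangleq\int_{-1}^1\widetilde\theta(y_1,s,t)\dd y_1,\qquad S(h,t)\triangleq\int_h^{h_1}a(s,t)k(s)\dd s .
\]
Under \eqref{eq:boot}, \eqref{eq:wk} gives
\begin{equation}\label{eq:aS}
 |a(s,t)|\le Cw(s)\quad\text{for }Z\le s\le h_0/2,\qquad |S(h,t)|\le Cb(h)\quad\text{for }Z\le h\le2h_1 .
\end{equation}

\subsection{Estimates on the velocity field}
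We first show that inside the barrier, $U$ is essentially the sum of a linear strain and the velocity of a vertical front.

\begin{proposition}\label{prop:U}
Assume \eqref{eq:boot} at time $t>0$. Let $y\in\mathbb K(t)$ with $y_2\le h_1$, and put $H=y_2+Z(t)$. Then
\begin{align}
 U_1(y)&=-S(H)\,y_1-\pi^{-1}|y|\,\mu(|y|)+O\big(\delta H\mu(H)+\nu w(H)\big),\label{eq:U1}\\
 U_2(y)&=S(H)\,y_2+O\big(\delta Hb(H)+\nu H\big).\label{eq:U2}
\end{align}
\end{proposition}

\begin{proof}
Note that $H\le\frac32h_1$ and $|y|\le2H\le h_0/4$. Decompose
\[
 \theta=\theta_*+\theta_{\rm near}+\theta_{\rm far}+\theta_{\rm out}.
\]
Here $\theta_{\rm near}$ and $\theta_{\rm far}$ are the parts of $\widetilde\theta$ in $[-1,1]\times[-h_0/2,h_0/2]$ at heights $|y_2'|\le4H$ and $|y_2'|>4H$, respectively. All four terms are odd in the second variable. We estimate the contribution of each to $U(y)$, that is, its velocity at $y$ minus its velocity at $0$.

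\emph{The outer part and inertia.} By Lemma~\ref{lem:N} and Proposition~\ref{prop:inertia}, the field $V=v+\cB\theta_{\rm out}$ has $C^{5/4}$ norm at most $\nu$ on $\{|y|\le h_0/4\}$. By parity, $V_2=\partial_2V_1=0$ on $\{y_2=0\}$. Hence, using \eqref{eq:wk},
\[
 |V_1(y)-V_1(0)|\le\nu\big(|y_1|+y_2^{5/4}\big)\le\nu w(H),\qquad |V_2(y)|\le\nu H .
\]

\emph{The vertical front.} By Lemma~\ref{lem:vert}, $\theta_*$ contributes $-\pi^{-1}|y|\mu(|y|)+O(\eps H\mu(H))$ to $U_1$. It contributes $O(H\mu(H))=O(\delta^2Hb(H))$ to $U_2$.

\emph{The near part.} On its support, $|y_1'|\le w(5H)\le C\delta^2H$. For $|x|\le8H$, \eqref{eq:mu} and \eqref{eq:N} give
\[
 |\nabla^2N(x)|\le C\mu(H)H^\eps|x|^{-1-\eps}\le C\mu(H)H^\eps|x_1|^{-1/2}|x_2|^{-1/2-\eps}.
\]
Integrating over the support, we find $|\cB\theta_{\rm near}|\le C\delta H\mu(H)$ both at $y$ and at $0$.

\emph{The far part.} At height $|y_2'|=s>4H$, its support satisfies $|y_1'|\le Cw(s)\le C\delta^2s$. By \eqref{eq:N} with $n=4$, the remainder in the first order Taylor expansion of $\cB\theta_{\rm far}$ at $0$ is at most
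\[
 CH^2\int_{4H}^{h_0/2}\delta^2s\cdot\mu(s)s^{-3}\dd s\le C\delta^2H\mu(H).
\]
By parity and incompressibility, $\nabla\cB\theta_{\rm far}(0)=\operatorname{diag}(-\widetilde S,\widetilde S)$, where
\[
 \widetilde S=-2\int_{y_2'>0}\partial_1^2\partial_2N(y')\,\theta_{\rm far}(y')\dd y' .
\]
We have $\partial_1^2\partial_2|x|=-s^{-2}$ at $x=(0,s)$. So \eqref{eq:N} gives $-2\partial_1^2\partial_2N(y')=(1+O(\delta^2))k(y_2')$ on the region of integration. By \eqref{eq:wk},
\[
 \widetilde S=\int_{4H}^{h_0/2}ak\dd s+O(\delta^2b(H))=S(H)+O(\delta^2b(H)).
\]
In the last step we used $|a|k\le C\delta^2\mu(s)/s$ on $[H,4H]$ and on $[h_1,h_0/2]$. Finally, $b(H)|y_1|\le b(H)w(H)=AH\mu(H)$. Thus replacing $\widetilde S$ by $S(H)$ produces errors of the stated size.
\end{proof}

The barrier condition alone says nothing about the sign of $S$. The sign comes from the evolution of $S$.

\begin{proposition}\label{prop:S}
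Assume \eqref{eq:boot} on $[0,t]$, and let $Z(t)\le H\le Z(t)+h_1/2$. Then
\[
 S(H,t)\ge-\tfrac1{50}\,b(H),\qquad\text{and}\qquad S(H,t)\ge\tfrac18\,b(H)\quad\text{if }\ t\,b(H)\ge5 .
\]
\end{proposition}

\begin{proof}
For $0\le\tau\le t$, let $h(\tau)=H-Z(t)+Z(\tau)$, so that $Z(\tau)\le h(\tau)\le h_1$.

\emph{Step 1: the Riccati equation.} In $Q$ we have $\partial_\tau\widetilde\theta+\dv(\widetilde\theta U)=-U_1\delta_0(y_1)$, and $\widetilde\theta$ vanishes near $y_1=\pm1$. Integrating in $y_1$ gives
\[
 \partial_\tau a+\partial_s\Phi=-U_1(0,s),\qquad\Phi(s)\triangleq\int_{-1}^1\widetilde\theta\,U_2(y_1,s)\dd y_1 .
\]
The functions $a$ and $\Phi$ are Lipschitz in $s$, and $a$ is Lipschitz in $\tau$. Therefore, for a.e.\ $\tau$,
\begin{equation}\label{eq:dS}
 \frac{\mathrm d}{\mathrm d\tau}S(h(\tau),\tau)=-\int_h^{h_1}U_1(0,s)k\dd s+\int_h^{h_1}\Phi k'\dd s+(\Phi k)(h)-(\Phi k)(h_1)-Z'(ak)(h).
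\end{equation}
For $s\in[h,h_1]$ we have $s\le s+Z\le2s$, and so $S(s+Z)=S(s)+O(\delta^2\mu(s))$. Proposition~\ref{prop:U} then yields
\begin{align*}
 -U_1(0,s)&=\pi^{-1}s\mu(s)+O\big(\delta s\mu(s)+\nu w(s)\big),\\
 \Phi(s)&=s\,a(s)S(s)+O\big(s\,w(s)(\delta b(s)+\nu)\big).
\end{align*}

Write $b=b(h)$, and note that $b\ge b(h_0)$, so that any constant $K$ is $O(\nu b)$. By \eqref{eq:wk} and the definition of $b$, the first term in \eqref{eq:dS} is
\[
 \frac{1+O(\delta)}{\pi^2}\int_h^{h_1}\mu(s)^2\,\frac{\mathrm ds}s+O(\nu b)=\frac{b^2}{\pi^2}+O(\delta b^2+\nu b).
\]
For the second term, use $sk'=-(2+O(\eps))k$, $\partial_sS=-ak$ and $S(h_1)=0$. With \eqref{eq:wk} and \eqref{eq:aS}, it equals
\[
 -2\int_h^{h_1}akS\dd s+O(\delta b^2+\nu b)=-S(h)^2+O(\delta b^2+\nu b).
\]
By \eqref{eq:Zdot} and \eqref{eq:aS}, the last three terms are $O(\mu(h)^2+\nu b)=O(\eps b^2+\nu b)$. We conclude that
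\begin{equation}\label{eq:Ric}
 \frac{\mathrm d}{\mathrm d\tau}S(h(\tau),\tau)=\frac{b^2}{\pi^2}-S^2+O(\delta b^2+\nu b).
\end{equation}

\emph{Step 2: integration.} Regard $b=b(h(\tau))$ and $\sigma\triangleq S(h(\tau),\tau)/b$ as functions of $\tau$. By \eqref{eq:bw} and \eqref{eq:Zdot}, $0\le\dot b\le\eps b^2$. Since $|\sigma|\le C$ and $\pi^{-2}>\frac1{10}$, \eqref{eq:Ric} gives, for small $\eps$,
\[
 \dot\sigma\ge b\big(\tfrac1{10}-\sigma^2\big)-\nu .
\]
Initially $|a|\le2d\le w(h(0))$. Hence $|S|\le Cw\mu/h\le C\delta^4b$ at $\tau=0$, and $|\sigma(0)|\le0.01$.

Let $\widetilde\sigma=\sigma+\int_0^\tau\nu$, so that $\sigma\le\widetilde\sigma\le\sigma+0.01$ by \eqref{eq:small}. Whenever $|\widetilde\sigma|\le0.15$, we have $\frac{\mathrm d}{\mathrm d\tau}\widetilde\sigma\ge b/20$. It follows that
\[
 \sigma(t)\ge\min\Big\{0.15,\ -0.01+\frac1{20}\int_0^tb\dd\tau\Big\}-0.01 .
\]
This proves the first claim. Suppose now that $t\,b(H)\ge5$. Since $\frac{\mathrm d}{\mathrm d\tau}b^{-1}\ge-\eps$, we have $b^{-1}\le t/5+\eps t\le t/4$ on $[0,t]$. Thus $\int_0^tb\dd\tau\ge4$, and $\sigma(t)\ge0.14$.
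\end{proof}

\subsection{The finite-time singularity analysis}
\begin{proof}[Proof of Theorem \ref{thm:blow}]
The function
\[
 \mathcal E(t)\triangleq\max_{y\in\Gamma_t}\frac{|y_1|}{w\big(\min\{y_2,h_0/2\}+Z(t)\big)}
\]
is continuous on $[0,\min\{T^*,T_d\})$, and $\mathcal E(0)\le\frac14$. We claim that
\begin{equation}\label{eq:claim}
 \mathcal E\le1\ \text{ on }[0,t_1]\qquad\Longrightarrow\qquad\mathcal E(t_1)\le\tfrac34 .
\end{equation}

Assume the left-hand side, so that \eqref{eq:boot} holds on $[0,t_1]$. Let $y(t)\in\Gamma_t$ be a trajectory. If $y_2(t_1)\ge h_1/4$, then $|y_1(t_1)|\le d+2MT_d$, and the quotient is at most $\frac12$ by \eqref{eq:small}. Otherwise $y_2(t)\le h_1/2$ for all $t\le t_1$, and Propositions~\ref{prop:U} and \ref{prop:S} apply along the trajectory. Put
\[
 H=y_2+Z,\qquad E=\frac{|y_1|}{w(H)}\le1,
\]
and abbreviate $b=b(H)$, $w=w(H)$, $S=S(H,t)$ and $S_\pm=\max\{\pm S,0\}$.

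We have $|y|\le(1+C\delta^2)H$, and $h\mu(h)$ is increasing. So \eqref{eq:U1} gives, for small $\eps$ and a.e.\ $t$,
\[
 \frac{\mathrm d}{\mathrm dt}|y_1|\le-S|y_1|+H\mu(H)+\nu w=-S|y_1|+A^{-1}bw+\nu w .
\]
From \eqref{eq:U2}, \eqref{eq:Zdot} and \eqref{eq:aS},
\[
 \frac{\dot H}H\ge-S_--(A^{-1}+C\delta)b-\nu,\qquad \frac{|\dot H|}H\le Cb+\nu .
\]
Since $0<Hw'/w\le2$ and $A=10^4$, these inequalities give, for small $\eps$,
\begin{equation}\label{eq:E}
 \dot E\le(3S_--S_+)E+\frac b{1000}+\nu .
\end{equation}

The strain needs a time of order $1/b$ to build up, so we distinguish two stages. By \eqref{eq:bw}, $|\dot b|\le\eps b(Cb+\nu)$ along the trajectory. Hence, whenever $tb\le5$,
\[
 \frac{\mathrm d}{\mathrm dt}(tb)\ge b\big(1-\eps(5C+1)\big)\ge\tfrac56\,b .
\]
Thus $\{t\le t_1:tb\le5\}$ is an interval $[0,t_2]$, and $\int_0^{t_2}b\dd t\le6$. On this interval, $S_-\le b/50$ by Proposition~\ref{prop:S}. So \eqref{eq:E} and \eqref{eq:small} give
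\[
 E(t_2)\le\frac14+6\Big(\frac3{50}+\frac1{1000}\Big)+\frac1{100}<0.63 .
\]
On $(t_2,t_1]$ we have $S\ge b/8$. There \eqref{eq:E} shows that $\dot E\le\nu$ whenever $E\ge\frac12$. Therefore $E(t_1)\le0.64$, which proves \eqref{eq:claim}.

By continuity, \eqref{eq:boot} holds for all $t<\min\{T^*,T_d\}$. The particles starting at $(\pm d,0)$ stay on the boundary and carry the temperatures $1$ and $0$. Their distance is at most $2w(Z(t))$, so
\[
 \|\partial_1\theta(t)\|_{L^\infty}\ge\frac1{2w(Z(t))} .
\]
The right-hand side tends to infinity as $t\to T_d$. By \eqref{eq:basic}, this is impossible if $T^*>T_d$. Hence $T^*\le T_d\le\min\{T,T_0\}$. Proposition~\ref{prop:inertia} bounds $\|u\|_{C^{3/4}}$ on $[0,T^*)$, and Proposition~\ref{prop:lwp} then shows that $\|\partial_1\theta\|_{L^\infty}$ is unbounded there.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:lwp} and Theorem \ref{thm:glob}}\label{app}

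\subsection{Proof of Proposition \ref{prop:lwp}}
Let $J_n$ be mollification at scale $1/n$ by a nonnegative radial kernel. It preserves the parities. Consider
\[
 \partial_tu+\PP(J_nu\cdot\nabla u)+\cL u=\PP(J_n\theta\,e_2),\qquad\partial_t\theta+J_nu\cdot\nabla\theta=0,
\]
with data $(J_nu_0,\theta_0)$. The energy estimate bounds all derivatives of $J_nu$, so this system has a global solution with $u$ smooth in $x$. It satisfies \eqref{eq:basic}. It also satisfies \eqref{eq:u54}, by the proof of \eqref{eq:duhu} with trajectories of $J_nu$, and
\begin{equation}\label{eq:H1}
 \frac{\mathrm d}{\mathrm dt}\|\nabla u\|_{L^2}\le C\|\nabla u\|_{L^\infty}\|\nabla u\|_{L^2}+C\|\partial_1\theta\|_{L^2}.
\end{equation}
The measure of the support of $\theta$ is conserved. Hence these estimates bound $\|u\|_{\mathbf X}+\|\nabla\theta\|_{L^\infty}$ uniformly in $n$, on a time interval depending only on this quantity at $t=0$ and on $\|\theta_0\|_{L^2\cap L^\infty}$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a regular solution.

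For two regular solutions with the same data, the energy estimate for the difference on $\RR^2_+$ reads
\[
 \frac{\mathrm d}{\mathrm dt}\|(u-u',\theta-\theta')\|_{L^2}^2\le C\big(1+\|\nabla u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big)\|(u-u',\theta-\theta')\|_{L^2}^2 .
\]
This gives uniqueness. Finally, suppose that $T^*<\infty$ and that $\|u\|_{C^{3/4}}+\|\partial_1\theta\|_{L^\infty}$ is bounded on $[0,T^*)$. Then \eqref{eq:u54} bounds $\|u\|_{C^{5/4}}$, and \eqref{eq:basic} and \eqref{eq:H1} bound $\|\nabla\theta\|_{L^\infty}$ and $\|u\|_{H^1}$. The solution therefore extends beyond $T^*$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:glob}}
Let $\cL=\Lambda$, and suppose that $T^*<\infty$. The constants $K$ may now depend on the data and on $T^*$.

We begin with the $L^2$ estimate of \cite{HKR}. Let $\mathcal R_j=\Lambda^{-1}\partial_1\Delta_j$, $\mathcal R=\sum_{j\ge j_0}\mathcal R_j$, and $G=\curl v=\curl u-\mathcal R\theta$. Then
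\[
 \partial_tG+u\cdot\nabla G+\Lambda G=\sum_{j\ge j_0}\dv F_j+\sum_{j<j_0}\Delta_j\partial_1\theta,\qquad F_j\triangleq\mathcal R_j(u\theta)-u\,\mathcal R_j\theta .
\]
If $\kappa_j$ is the kernel of $\mathcal R_j$, then
\[
 F_j(x)=\int\kappa_j(z)\big(u(x-z)-u(x)\big)\theta(x-z)\dd z .
\]
Since $\dv u=0$, the function $\dv F_j$ is given by the same integral with $\nabla\kappa_j\cdot$ in place of $\kappa_j$. Hence
\[
 2^j\|F_j\|_{L^2}+\|\dv F_j\|_{L^2}\le C\|\nabla u\|_{L^2}\|\theta\|_{L^\infty}.
\]
By interpolation, $\|\dv F_j\|_{H^{-1/2}}\le K2^{-j/2}\|\nabla u\|_{L^2}$. Also $\|\nabla u\|_{L^2}\le\|G\|_{L^2}+\|\theta_0\|_{L^2}$. The energy estimate for $G$, which is justified by mollification because $u$ is Lipschitz before $T^*$, now gives
\[
 \frac{\mathrm d}{\mathrm dt}\|G\|_{L^2}^2+\|G\|_{H^{1/2}}^2\le K\big(1+\|G\|_{L^2}^2\big).
\]
Since $[u]_{1/2}\le C\|\curl u\|_{L^4}\le K(\|G\|_{H^{1/2}}+\|\theta_0\|_{L^4})$, we obtain $[u]_{1/2}\in L^2(0,T^*)$.

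Next apply \eqref{eq:duhu} from a time $t_0<T^*$, with $\sigma=\frac12$, $\sigma'=\frac34$ and $\ell_j=2^j$. By the Cauchy--Schwarz inequality in time,
\[
 \sup_{[t_0,t]}\|u\|_{C^{3/4}}\le K\big(1+\|u(t_0)\|_{C^{3/4}}\big)+K\big\|[u]_{1/2}\big\|_{L^2(t_0,T^*)}\sup_{[t_0,t]}\|u\|_{C^{3/4}} .
\]
Taking $t_0$ close to $T^*$ shows that $\|u\|_{C^{3/4}}$ is bounded on $[0,T^*)$. Moreover $\|\Delta_j\cB\theta_0\|_{L^\infty}\le C2^{-2j}\|\partial_1\theta_0\|_{L^\infty}$, so $v_0\in C^{5/4}$. Then \eqref{eq:v54} bounds $\|v\|_{C^{5/4}}$ on $[0,T^*)$. Consequently
\[
 \|\nabla u\|_{L^\infty}\le K+C\sum_{j\ge j_0}\min\big\{\|\theta\|_{L^\infty},2^{-j}\|\partial_1\theta\|_{L^\infty}\big\}\le K\log\big(e+\|\nabla\theta\|_{L^\infty}\big).
\]
With \eqref{eq:basic} and Gr\"onwall's inequality, this bounds $\|\nabla\theta\|_{L^\infty}$ on $[0,T^*)$, contradicting Proposition~\ref{prop:lwp}.\qed

\end{document}
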